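\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\title[The first $\ell^2$-Betti number of torsion groups]{A short proof of an upper bound for the first $\ell^2$-Betti number of torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
Feldkamp and Kionke proved that the first $\ell^2$-Betti number of a group of prime exponent $p$ is at most $2p-2$. We give a short proof, with the bound $1$, by showing that an $\ell^2$-cocycle on a finitely generated group of prime exponent is determined by two vectors.

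An independent argument with random walks shows that the first $\ell^2$-Betti number vanishes for all groups of finite exponent.
\end{abstract}

\maketitle

The first $\ell^2$-Betti number measures how many cocycles a group has with values in its regular representation. Feldkamp and Kionke \cite[Thm.~0.1]{FK} showed that it is at most $2p-2$ for groups of prime exponent $p$. Building on Pichot \cite{Pichot}, they derive a variational formula for the dimension of the cycle space of a Cayley graph. They estimate it by counting edges in the cycles $(ab)^p$, where $a$ and $b$ run through a minimal generating set. In this note the formula and the count are replaced by a uniqueness statement: a cocycle that vanishes on an infinite subgroup is zero (see Lemma~\ref{lem:unique}). The resulting proof takes two paragraphs.

\begin{theorem}\label{thm:bound}
Every group $G$ of prime exponent $p$ satisfies $b_1^{(2)}(G) \leq 1$. In particular, $b_1^{(2)}(G) \leq 2p-2$.
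\end{theorem}

The relations $(ab)^p$ are taken from \cite{FK}. The idea of letting $b$ run through an infinite subgroup appears in work of Donoso-Echenique and Silva \cite[Prop.~2.5]{DS}, which is the closest precedent for Lemma~\ref{lem:unique}. They construct invariant random graphs to show that the cost of a countable group of finite exponent is at most the cost of any infinite subgroup, provided that non-trivial elements have finite centralizers. They also bound the cost, and hence the first $\ell^2$-Betti number, of finitely generated groups of prime exponent, so our emphasis is on the proof rather than the constant. The strategy of bounding $b_1^{(2)}$ by restricting cocycles to a subgroup is that of Peterson and Thom \cite[Thm.~5.6]{PT}.

\medskip

Combining their bound with theorems of Gaboriau \cite{Gaboriau} and Ivanov \cite{Ivanov}, Feldkamp and Kionke deduce that the free Burnside groups $B(m,p)$ have vanishing first $\ell^2$-Betti number for large primes $p$, and they expect this for all primes \cite[Cor.~0.2, Rem.~2.3]{FK}. Large odd exponents are treated in \cite{DS}. A second argument, which is not needed for Theorem~\ref{thm:bound}, confirms the expectation and uses nothing about the structure of Burnside groups.

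\begin{theorem}\label{thm:vanishing}
Every group $G$ of finite exponent satisfies $b_1^{(2)}(G) = 0$. In particular, $b_1^{(2)}(B(m,n)) = 0$ for all $m,n \geq 1$.
\end{theorem}

Section~\ref{sec:cocycles} recalls the standard facts that we use. Theorem~\ref{thm:bound} is proved in Section~\ref{sec:prime} and Theorem~\ref{thm:vanishing} in Section~\ref{sec:walks}.

\section{Betti numbers and cocycles}\label{sec:cocycles}

We say that a group $G$ has \emph{exponent $n$} if $g^n = 1$ for all $g \in G$. The group acts on $\ell^2(G)$ by $(g\xi)(v) = \xi(g^{-1}v)$. A \emph{cocycle} is a map $c \colon G \to \ell^2(G)$ such that
\[
  c(gh) = c(g) + g\,c(h) \qquad \text{for all } g,h \in G.
\]
The elements on which a cocycle vanishes form a subgroup. Cocycles of the form $g \mapsto g\xi - \xi$ are called \emph{inner}. We write $Z^1(G)$ for the space of cocycles and $B^1(G)$ for the subspace of inner ones.

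Both spaces are modules over the group von Neumann algebra $\cN G$, which acts on $\ell^2(G)$ from the right. L\"uck's dimension function for $\cN G$-modules is additive in short exact sequences and satisfies $\dim \ell^2(G) = 1$; see \cite[Ch.~6]{Luck}. By definition $b_1^{(2)}(G) = \dim H_1(G;\cN G)$, and this is zero if $G$ is finite. For countably infinite $G$ there is the usual cohomological description
\begin{equation}\label{eq:betti}
  b_1^{(2)}(G) = \dim \bigl(Z^1(G)/B^1(G)\bigr) = \dim Z^1(G) - 1.
\end{equation}
The first equality is \cite[Thm.~2.2]{PT}. The second holds because $\ell^2(G)$ has no non-zero invariant vector, so that $B^1(G) \cong \ell^2(G)$.

A well-known reduction allows us to work with finitely generated groups.

\begin{lemma}\label{lem:fg}
For every group $G$ we have $b_1^{(2)}(G) \leq \sup_H b_1^{(2)}(H)$, where $H$ runs through the finitely generated subgroups of $G$.
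\end{lemma}
\begin{proof}
The module $H_1(G;\cN G)$ is the directed colimit of the modules $H_1(H;\cN G)$. These have dimension $b_1^{(2)}(H)$, since induction from $\cN H$ to $\cN G$ is exact and preserves dimension \cite[Thm.~6.29]{Luck}. The dimension of a directed colimit is the supremum of the dimensions of the images of its terms \cite[Thm.~6.13]{Luck}.
\end{proof}

\section{Groups of prime exponent}\label{sec:prime}

\begin{lemma}\label{lem:unique}
Let $G$ be a group of prime exponent $p$. If $c \in Z^1(G)$ vanishes on an infinite subgroup $H$, then $c = 0$.
\end{lemma}
\begin{proof}
Let $g \in G$ and put $\xi = c(g)$. Choose distinct elements $h_1,h_2,\ldots$ of $H$. Then $c(gh_i) = \xi$ for every $i$, and therefore
\[
  0 = c\bigl((gh_i)^p\bigr) = \xi + \sum_{j=1}^{p-1} (gh_i)^j \xi.
\]
For $0<j<p$ the map $u \mapsto u^j$ is a bijection of $G$, because $j$ is invertible modulo $p$. So the elements $(gh_1)^j, (gh_2)^j, \ldots$ are distinct. Since $\xi$ is square-summable, $(gh_i)^j\xi$ tends to $0$ pointwise as $i \to \infty$. Hence $\xi = 0$.
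\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
By Lemma~\ref{lem:fg} it suffices to treat an infinite, finitely generated group $G$. Adjoining generators to the trivial group one at a time, we find a finite subgroup $K$ and an element $a$ such that $H = \langle K,a \rangle$ is infinite. We claim that the $\cN G$-linear map
\[
  Z^1(G) \longrightarrow \ell^2(G) \oplus \ell^2(G), \qquad
  c \longmapsto \Bigl( c(a),\ \sum_{k \in K} c(k) \Bigr)
\]
is injective. If $c$ lies in the kernel, then for every $h \in K$
\[
  0 = \sum_{k \in K} c(hk) = |K|\,c(h) + h \sum_{k \in K} c(k) = |K|\,c(h).
\]
Thus $c$ vanishes on $K$ and on $a$, hence on $H$, and Lemma~\ref{lem:unique} gives $c = 0$. It follows that $\dim Z^1(G) \leq 2$, and $b_1^{(2)}(G) \leq 1$ by \eqref{eq:betti}.
\end{proof}

\begin{remark}
In \cite[Thm.~2.1]{FK} the bound $2p-2$ is stated for $\bar b_1^{(2)}(G)$, the lower limit of $b_1^{(2)}(H)$ over the finitely generated subgroups $H \leq G$. Theorem~\ref{thm:bound} applies to each of these subgroups, so $\bar b_1^{(2)}(G) \leq 1$ as well.
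\end{remark}

\section{Random walks and Burnside groups}\label{sec:walks}

In this section $G$ is a group of exponent $n$ with a finite symmetric generating set $S$, and $|g|$ is the word length of $g$. Given $x,y \in G$ and $t = yx^{-1}$, the sequence $tx, t^2x, \dots, t^nx$ leads from $y$ to $x$. We use it to compare the values of a function at two random points.

\begin{lemma}\label{lem:random}
Let $f \colon G \to \bbC$ and put $\Delta(w,z) = |f(wz)-f(w)|$. Assume that
\begin{equation}\label{eq:energy}
  \sum_{w \in G} \Delta(w,z)^2 \leq |z|^2 \qquad \text{for all } z \in G.
\end{equation}
Let $0<\epsilon<1$. Let $x,y$ be independent random elements of length at most $r$, each of which takes any given value with probability at most $\epsilon^2$. Then
\[
  \bbE\,|f(x)-f(y)| \leq 8(n+1)^2\, r \sqrt{\epsilon}.
\]
\end{lemma}
\begin{proof}
Put $t = yx^{-1}$. For $0 \leq i \leq n$ consider the sets of likely values of $t^i$, given $x$ or given $y$:
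\[
  X_i = \{ k \in G : \bbP(t^i = k \mid x) > \epsilon \}, \qquad
  Y_i = \{ k \in G : \bbP(t^i = k \mid y) > \epsilon \}.
\]
The set $X_i$ depends only on $x$, and $Y_i$ only on $y$. Each has at most $1/\epsilon$ elements, all of length at most $2nr$. Define
\[
  U_i = \begin{cases} \Delta(t^i,x) & \text{if } t^i \notin X_i,\\
                      \Delta(t,t^ix) & \text{if } t^i \in X_i,\end{cases}
  \qquad
  V_i = \begin{cases} \Delta(t^i,y) & \text{if } t^i \notin Y_i,\\
                      \Delta(t^{-1},t^iy) & \text{if } t^i \in Y_i.\end{cases}
\]
Given $x$, the element $t^i$ takes each value outside $X_i$ with probability at most $\epsilon$, and $t$ takes each value with probability at most $\epsilon^2$. Hence \eqref{eq:energy} yields
\begin{align*}
  \bbE(U_i^2 \mid x)
  &\leq \epsilon \sum_{w \in G} \Delta(w,x)^2 + \sum_{k \in X_i} \epsilon^2 \sum_{w \in G} \Delta(w,kx)^2\\
  &\leq \epsilon r^2 + \epsilon (2n+1)^2 r^2 \ \leq\ \epsilon (2n+2)^2 r^2.
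\end{align*}
The same estimate holds for $\bbE(V_i^2 \mid y)$, because $t^{-1} = xy^{-1}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:small}
  \bbE\,U_i \leq (2n+2)\, r \sqrt{\epsilon} \qquad \text{and} \qquad \bbE\,V_i \leq (2n+2)\, r \sqrt{\epsilon}.
\end{equation}

Now fix an outcome $(x,y)$. Since $t^0 = t^n = 1$ for all outcomes, we have $t^0 \in X_0$ and $t^n \in Y_n$. Let $l \in \{1,\dots,n\}$ be minimal with $t^l \in Y_l$, and let $j \in \{0,\dots,l-1\}$ be maximal with $t^j \in X_j$. For $j<i<l$ the power $t^i$ lies in neither $X_i$ nor $Y_i$. Using $y = tx$ and comparing with $f(t)$, $f(t^i)$ and $f(t^{-1})$ respectively, we get
\begin{align*}
  |f(y) - f(t^{j+1}x)| &\leq U_0 + U_j,\\
  |f(t^ix) - f(t^{i+1}x)| &\leq U_i + V_i \qquad (j<i<l),\\
  |f(t^lx) - f(x)| &\leq V_l + V_n.
\end{align*}
Adding these inequalities gives $|f(x)-f(y)| \leq 2\sum_{i=0}^n (U_i+V_i)$. It remains to take expectations and apply \eqref{eq:small}.
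\end{proof}

We apply the lemma to the harmonic functions that come from cocycles. This passage from cocycles to functions is classical; see \cite{BV}.

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
By Lemma~\ref{lem:fg} we can take $G$, $n$ and $S$ as above. The first $\ell^2$-Betti number of an amenable group is zero \cite[Thm.~0.2]{CG}, so suppose that $G$ is not amenable. By Kesten's theorem \cite{Kesten}, the operator $A = \frac{1}{|S|}\sum_{s \in S} s$ on $\ell^2(G)$ then has norm $\rho < 1$.

In view of \eqref{eq:betti} it suffices to show that every cocycle $c$ is inner. After adding the inner cocycle $g \mapsto g\xi-\xi$ with $\xi = (1-A)^{-1} \frac{1}{|S|}\sum_{s \in S} c(s)$, we have $\sum_{s \in S} c(s) = 0$. We shall prove that now $c = 0$. Rescale $c$ so that $\Vert c(s) \Vert \leq 1$ for all $s \in S$; then $\Vert c(z) \Vert \leq |z|$ for all $z \in G$. Fix $v \in G$ and put $f(g) = c(g)(v)$. The cocycle identity gives
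\[
  f(wz) - f(w) = c(z)(w^{-1}v).
\]
Summing the squared absolute values over $w \in G$, we obtain \eqref{eq:energy}. Summing the identity over $z \in S$, we obtain the mean value property $f(w) = \frac{1}{|S|}\sum_{s \in S} f(ws)$.

Let $s_1,\dots,s_{2r}$ be independent and uniformly distributed in $S$, and put $x = s_1 \cdots s_r$ and $y = s_{r+1} \cdots s_{2r}$. Each of $x$ and $y$ takes the value $g$ with probability $\langle A^r\delta_1,\delta_g \rangle \leq \rho^r$. The mean value property gives $\bbE(f(x) \mid s_1) = f(s_1)$ and $\bbE(f(y) \mid s_1) = f(1) = 0$. Therefore Lemma~\ref{lem:random}, with $\epsilon = \rho^{r/2}$, shows that
\[
  \frac{1}{|S|}\sum_{s \in S} |f(s)| \leq \bbE\,|f(x)-f(y)| \leq 8(n+1)^2\, r \rho^{r/4}.
\]
Letting $r \to \infty$, we find $c(s)(v) = 0$ for all $s \in S$. As $v$ was arbitrary and $S$ generates $G$, we conclude that $c = 0$.
\end{proof}

\begin{remark}
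\begin{enumerate}
\item Theorem~\ref{thm:vanishing} does not extend to all torsion groups. L\"uck and Osin \cite{LO} constructed finitely generated torsion groups with positive first $\ell^2$-Betti number.
\item Donoso-Echenique and Silva \cite{DS} ask whether a countable group of finite exponent can have cost greater than $1$. We do not answer this question. By Theorem~\ref{thm:vanishing}, Gaboriau's inequality $\mathrm{cost}(G) \geq 1 + b_1^{(2)}(G)$ for infinite groups \cite[Cor.~3.23]{Gaboriau} would be strict for any such group.
\end{enumerate}
\end{remark}

\end{document}
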